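\documentclass[11pt, reqno]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\def\b{\mathbb }
\def\phi{\varphi }
\newcommand{\g}{\mathbf g}
\newcommand{\Ch}{\mathcal C}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Two-sided Estimates for Dunkl's Intertwining Operator}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a finite reflection group on $\b R^N$ and a non-negative multiplicity function, Dunkl's intertwining operator is represented by probability measures $\mu_x$. We determine these measures up to a bounded factor: $\mu_x$ lies between two constant multiples of one explicit finite sum of Dirichlet averages over points of the orbit of $x$, and the constants do not depend on $x$. We also obtain sharp upper and lower bounds for the Dunkl kernel of every reflection group, including those conjectured by Graczyk and Sawyer, and the exact range of $L^p$-integrability of the density of $\mu_x$. Finally, we show that the intertwining operator is not positive for any other multiplicity function.
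\end{abstract}

\noindent
2020 AMS Subject Classification: Primary: 33C52; Secondary: 33C67, 35K08, 60J27.

\smallskip
\noindent
Keywords and phrases: Dunkl operators, intertwining operator, Dirichlet averages, sharp kernel estimates.

\section{Introduction and results}

Many basic objects of Dunkl theory, such as the exponential kernel and the heat kernel, are obtained by applying the intertwining operator to an elementary function. R\"osler \cite{R1} proved that this operator is positive. In the present paper we make this theorem quantitative, by giving matching upper and lower bounds for the operator itself.

Let $G\subset O(N,\b R)$ be a finite reflection group with root system $R$ and positive subsystem $R_+$. The roots need not span $\b R^N$. We normalize them by $|\alpha|^2=2$, so that the reflections of $G$ are $\sigma_\alpha x=x-\la\alpha,x\ra\alpha$. Given a $G$-invariant function $k$ on $R$, the Dunkl operators \cite{D1} are
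\[
T_\xi f(x)=\partial_\xi f(x)+\sum_{\alpha\in R_+}k(\alpha)\la\alpha,\xi\ra\,
\frac{f(x)-f(\sigma_\alpha x)}{\la\alpha,x\ra}.
\]
The function $k$ is called regular if there is a degree-preserving linear isomorphism $V_k$ of the polynomials with $V_k1=1$ and $T_\xi V_k=V_k\partial_\xi$. This intertwining operator is then unique, and every $k\geq0$ is regular (\cite{D2}, \cite{DJO}). The main theorem of \cite{R1} says that for $k\geq 0$ there are unique compactly supported probability measures $\mu_x$ with
\[
V_kf(x)=\int f\,d\mu_x\qquad(x\in\b R^N).
\]
We use this formula to define $V_kf$ for all Borel functions $f\geq 0$. The Laplace transform of $\mu_x$ is the Dunkl kernel,
\begin{equation}\label{laplace}
K(x,y)=\int e^{\la\xi,y\ra}\,d\mu_x(\xi).
\end{equation}

Roots with $k(\alpha)=0$ do not enter the Dunkl operators, and the remaining ones form a root system. Passing to this subsystem, \emph{we assume without loss of generality that $k>0$ on $R\neq\emptyset$}; the only exception is Proposition \ref{converse}. For arbitrary $G$, the following is known about $\mu_x$.
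\begin{enumerate}\itemsep=0pt
\item[1.] R\"osler and de Jeu \cite{RJ} showed that $\mu_x$ has no atoms for regular $x$. They conjectured that it is absolutely continuous if $R$ spans $\b R^N$; see also \cite{BR}.
\item[2.] Langen \cite{L1} proved this for $k>1/2$, with a density in $L^2$.
\item[3.] Jiang, Jing, Liu and Wang \cite{JJLW} represented $\mu_x$ by a Markov chain on the orbit $Gx$. They deduced that for all $x$ and $k>0$, it has the same null sets as Lebesgue measure on the convex hull ${\rm co}(Gx)$. A fixed point approach to absolute continuity and to the support is described in \cite{L2}, and complex multiplicities are treated in \cite{Y}.
\end{enumerate}
These results leave open how large the density is, where it vanishes or blows up, and how it degenerates when $x$ approaches the walls. Our theorems answer these questions up to constants.

For positive measures or functions, $A\lesssim B$ means that $A\leq CB$ with a constant $C$ depending only on $R$ and $k$, and $A\asymp B$ means $A\lesssim B\lesssim A$. For measures, the inequality is required on every Borel set. Put
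\[
\gamma:=\sum_{\alpha\in R_+}k(\alpha),\qquad
\phi(t):=\prod_{\alpha\in R_+}t_\alpha^{\,k(\alpha)-1}\quad\text{for } t=(t_\alpha)_{\alpha\in R_+}.
\]
For $b>0$ we define the \emph{box measure} $\beta_x^b$ by
\[
\int f\,d\beta_x^b:=\int_{[0,b]^{R_+}}f\Bigl(x-\sum_{\alpha\in R_+}t_\alpha\la\alpha,x\ra\alpha\Bigr)\phi(t)\,dt .
\]
It is a convolution of one-dimensional measures, one for each reflection. Our first result encloses $\mu_x$ between two of these.

\begin{theorem}\label{box}
There are constants $0<\epsilon<b$, depending only on $R$ and $k$, such that
\[
\beta_x^\epsilon\,\lesssim\,\mu_x\,\lesssim\,\beta_x^b\qquad\text{for all }x\in\b R^N.
\]
\end{theorem}

The two sides have different supports. To obtain the same measure on both sides, we must take all points of the orbit into account. A \emph{chain} of length $|\g|=n\geq0$ is a sequence $\g=(g_0,\ldots,g_n)$ in $G$ such that $g_0$ is the identity and each $g_{j-1}^{-1}g_j$ is a reflection. Put $a:=\gamma+2|R_+|$ and define the measure $\nu_x^\g$ by
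\begin{equation}\label{model}
\int f\,d\nu_x^\g:=\int_{S}f\Bigl(\sum_{j=0}^ns_j\,g_jx+\sum_{\alpha\in R_+}t_\alpha\,\sigma_\alpha g_nx\Bigr)\,s_n^{\,a}\,\phi(t)\,ds_0\cdots ds_{n-1}\,dt .
\end{equation}
Here $S$ is the simplex $\{s_j\geq0,\ t_\alpha\geq0,\ \sum s_j+\sum t_\alpha=1\}$. Thus $\nu_x^\g$ is an unnormalized Dirichlet average with knots in $Gx$. The following is our main result.

\begin{theorem}\label{main}
There is a constant $C$, depending only on $R$ and $k$, such that for all $x\in\b R^N$ and all Borel functions $f\geq0$,
\[
\frac1C\sum_{|\g|\leq|G|^2}\int f\,d\nu_x^\g\;\leq\;V_kf(x)\;\leq\;C\sum_{|\g|\leq|G|^2}\int f\,d\nu_x^\g .
\]
\end{theorem}

In other words, the density of $\mu_x$ with respect to the explicit measure $\sum\nu_x^\g$ lies between $1/C$ and $C$. There is no restriction on the group, on the size of $k$, or on the position of $x$. Exact formulas for $V_k$ as a Dirichlet average are known for special groups and special classes of functions, see e.g.\ \cite{X}. We do not obtain an exact formula of this kind in general, and we have not tried to optimize $a$ or the length $|G|^2$.

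An application concerns the size of the Dunkl kernel. Let $\Ch=\{x:\la\alpha,x\ra>0\text{ for all }\alpha\in R_+\}$ be the open chamber. In Theorem \ref{kernel} we determine $K(x,y)$ up to constants for all $x,y\in\b R^N$. In particular, for $x,y\in\overline\Ch$,
\begin{equation}\label{GSconj}
\frac1{|G|}\sum_{g\in G}K(gx,y)\,\asymp\,K(x,y)\,\asymp\, e^{\la x,y\ra}\prod_{\alpha\in R_+}\bigl(1+\la\alpha,x\ra\la\alpha,y\ra\bigr)^{-k(\alpha)}.
\end{equation}
The estimate for the group average was conjectured by Graczyk and Sawyer \cite{GS1}, who proved it in type $A$ \cite{GS2}. Sharp bounds for $K$ itself were found for $A_2$ in \cite{GS3} and for dihedral groups by Anker and Trojan \cite{AT}. For general groups, Dziuba\'nski and Hejna \cite{DH} gave upper and lower bounds for the heat kernel, with different constants in the Gaussian factors of the two sides.

Our starting point is the Markov chain of \cite{JJLW}. In Section 2 we run it along segments which need not pass through the origin. This leads to an inequality between $\mu_x$ and the measures of parabolic subgroups, and it is the source of the uniformity in $x$. Section 3 contains the proof of Theorem \ref{box}. In Section 4 we derive Theorem \ref{main} by stopping the chain at an element where it has already spent a long time. Section 5 treats the kernel estimates, the $L^p$-regularity of $\mu_x$, and the necessity of the condition $k\geq0$.

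\section{Reflection chains along a segment}

We shall use the standard properties of the Dunkl kernel (\cite{D2}, \cite{R1}): it is analytic and symmetric, $K(gx,gy)=K(x,y)$ for $g\in G$, $K(rx,y)=K(x,ry)$, $K(0,y)=1$, and $T_\xi K(\cdot,y)=\la\xi,y\ra K(\cdot,y)$. Consequently $\mu_{rgx}$ is the image of $\mu_x$ under $\xi\mapsto rg\xi$, for $r>0$ and $g\in G$. We also use that a measure is determined by its Laplace transform, if this converges absolutely on a non-empty open set. For basic facts on root systems we refer to \cite{Hu}.

For $z\in\b R^N$ let $R_z:=\{\alpha\in R:\la\alpha,z\ra=0\}$. If $R'\subseteq R$ is a root subsystem, then $\mu_x^{R'}$ and $K^{R'}$ denote the measures and the kernel on $\b R^N$ which belong to $R'$ and $k|_{R'}$. In particular $\mu_x^\emptyset=\delta_x$.

Suppose that either $z,v\in\overline\Ch$, or $z=0$ and $v$ is arbitrary. For $\alpha\in R_+$ and $r>0$ put
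\[
\lambda_\alpha(r):=\frac{k(\alpha)}r\quad\text{if }\alpha\in R_z,\qquad
\lambda_\alpha(r):=\frac{k(\alpha)\la\alpha,v\ra}{\la\alpha,z+rv\ra}\quad\text{otherwise}.
\]
Take independent Poisson processes on $(0,1]$ with the intensities $\lambda_\alpha$. They define a random path $g(r)$ in $G$, with time running \emph{downwards}: $g(1)$ is the identity, and at each point of the process with index $\alpha$ the current element is multiplied from the right by $\sigma_\alpha$. The processes with $\alpha\notin R_z$ have only finitely many points, and the other reflections fix $z$. Hence
\[
Y:=\int_0^1g(r)v\,dr\qquad\text{and}\qquad Z:=\lim_{r\downarrow0}g(r)z\in Gz
\]
are well-defined. For $z=0$, the following lemma is the representation of \cite{JJLW}; it belongs to the class of Markovian stick-breaking measures studied in \cite{DLS}.

\begin{lemma}\label{FK}
$\mu_{z+v}=\b E\,[\,\delta_Y*\mu_Z\,]$.
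\end{lemma}

\begin{proof}
Fix $y$ and put $u_g(r):=K(g(z+rv),y)=K(z+rv,g^{-1}y)$. The eigenvalue equation for $T_v$ at the point $z+rv$ reads
\begin{equation}\label{ode}
u_g'=\la gv,y\ra\,u_g+\sum_{\alpha\in R_+}\lambda_\alpha\,(u_{g\sigma_\alpha}-u_g).
\end{equation}
(If $\alpha$ is orthogonal to both $z$ and $v$, then it does not contribute to $T_v$, and $u_{g\sigma_\alpha}=u_g$.) The functions
\[
\pi_g(r):=\b E\Bigl[\exp\Bigl(\int_r^1\la g(r')v,y\ra\,dr'\Bigr)\mathbf 1_{\{g(r)=g\}}\Bigr]
\]
satisfy Kolmogorov's equation $-\pi_g'=\la gv,y\ra\pi_g+\sum_\alpha\lambda_\alpha(\pi_{g\sigma_\alpha}-\pi_g)$. Therefore $\sum_g\pi_gu_g$ is constant on $(0,1]$. Its value at $r=1$ is $K(z+v,y)$. By bounded convergence, its limit for $r\downarrow0$ is $\b E[e^{\la Y,y\ra}K(Z,y)]$. Now use \eqref{laplace}.
\end{proof}

The case $z=0$ says that $\mu_x$ is the law of $\int_0^1g(r)x\,dr$, where the path has the rates $k(\alpha)/r$ and does not depend on $x$. It follows that ${\rm supp}\,\mu_x\subseteq{\rm co}(Gx)$ and that $x\mapsto\mu_x$ is weakly continuous. The general case gives the key inequality.

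\begin{corollary}\label{factor}
Let $z,v\in\overline\Ch$ and
\[
p(z,v):=\prod_{\alpha\in R_+\setminus R_z}\Bigl(\frac{\la\alpha,z\ra}{\la\alpha,z+v\ra}\Bigr)^{k(\alpha)} .
\]
Then $\mu_{z+v}\geq p(z,v)\,\mu_v^{R_z}*\mu_z$. The Laplace transform of the difference at $y$ is at most $(1-p(z,v))\,e^{|v||y|}\max_{g\in G}K(gz,y)$.
\end{corollary}

\begin{proof}
The number $p(z,v)$ is the probability that the Poisson processes with $\alpha\notin R_z$ have no points. Given this event, $Z=z$, and $Y$ has the law $\mu_v^{R_z}$ by Lemma \ref{FK} for the system $R_z$. On the complement we use $|Y|\leq|v|$ and $Z\in Gz$.
\end{proof}

\section{Comparison with box measures}

This section contains the proof of Theorem \ref{box}. It rests on two propositions which compare the representing measures with a convolution of measures on rays. Fix $\omega\in\overline\Ch$ such that $J:=R_+\setminus R_\omega$ is not empty, and put
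\[
\kappa:=\sum_{\alpha\in J}k(\alpha),\qquad \Delta(y):=\prod_{\alpha\in J}\la\alpha,y\ra^{k(\alpha)},\qquad h(\xi):=-\la\xi,\omega\ra .
\]
Let $\Lambda$ be the image of the measure $\prod_{\alpha\in J}t_\alpha^{k(\alpha)-1}dt_\alpha/\Gamma(k(\alpha))$ on $(0,\infty)^J$ under the map $t\mapsto-\sum_{\alpha\in J}t_\alpha\alpha$. It is carried by $\{h\geq0\}$, finite on each set $\{h\leq\eta\}$, and its Laplace transform on $\Ch$ is $1/\Delta$.

\begin{proposition}\label{lowerprop}
There are $c,\eta>0$, depending on $\omega$, such that $\delta_{-\omega}*\mu_\omega\geq\frac c2\,\Lambda$ on the set $\{h\leq\eta\}$.
\end{proposition}

\begin{proposition}\label{upperprop}
There is $c'>0$, depending on $\omega$, such that $\Delta(x)\,\mu_x\leq c'\,\Lambda*\mu_x^{R_\omega}$ for all $x\in\Ch$.
\end{proposition}

The second statement is modelled on the classical fact that weight multiplicities are bounded by those of a generalized Verma module. Both proofs need the asymptotics of $K$ along the ray through $\omega$. Such asymptotics were derived from the differential system in \cite{RJ} for regular arguments. As we need singular $\omega$, we give a direct argument.

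\begin{lemma}\label{asym}
For $u\in G\omega$ put $f_u(s,y):=s^\kappa e^{-s\la\omega,y\ra}K(su,y)$. There is a constant $c>0$ such that for $y\in\Ch$ and $s\to\infty$,
\[
f_\omega(s,y)\to c/\Delta(y),\qquad f_u(s,y)=O(1/s)\quad(u\neq\omega).
\]
\end{lemma}

\begin{proof}
For each $u\in G\omega$, the multiplicities of the roots in $R_+\setminus R_u$ add up to $\kappa$. So \eqref{ode} with $z=0$ gives
\begin{equation}\label{fu}
\partial_sf_u=-\la\omega-u,y\ra f_u+\frac1s\sum_{\alpha\in R_+\setminus R_u}k(\alpha)f_{\sigma_\alpha u}.
\end{equation}
All $f_u$ are positive, and $\theta:=\min_{u\neq\omega}\la\omega-u,y\ra>0$. With $f:=f_\omega$ and $F:=\sum_{u\neq\omega}f_u$ we get
\[
0\leq\partial_sf\leq\frac\kappa s\,F,\qquad \partial_sF\leq-\theta F+\frac\kappa s\,(F+f).
\]
Since $f$ increases, it follows for $s\geq s_0:=\max(1,2\kappa/\theta)$ that
\[
F(s)\leq e^{-\theta(s-s_0)/2}F(s_0)+\kappa f(s)\int_{s_0}^se^{-\theta(s-r)/2}\,\frac{dr}r=O\bigl(f(s)/s\bigr).
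\]
Hence $\partial_s\log f=O(s^{-2})$. So $f$ has a finite positive limit, and $F=O(1/s)$ locally uniformly in $y\in\Ch$. The eigenvalue equations in the variable $y$ give
\[
\nabla_y\bigl(\Delta f_\omega\bigr)=\Delta(y)\sum_{\alpha\in J}\frac{k(\alpha)\,\alpha}{\la\alpha,y\ra}\,f_{\sigma_\alpha\omega}.
\]
This tends to $0$ locally uniformly on $\Ch$. Therefore the limit of $\Delta f_\omega$ is constant.
\end{proof}

\begin{proof}[{\bf Proof of Proposition \ref{lowerprop}}]
1. For $u\in G\omega$ put $m_u:=\delta_{-\omega}*\mu_u$, and let $m:=\sum_{u\neq\omega}m_u$. These measures are carried by $\{h\geq0\}$. Write $D_s$ for the image of a measure under $\xi\mapsto s\xi$. Then $f_u(s,\cdot)$ is the Laplace transform of $s^\kappa D_sm_u$. Integrating \eqref{fu} for $u=\omega$ over $[1,\infty)$ and using Lemma \ref{asym}, we obtain
\begin{equation}\label{cone}
c\,\Lambda=m_\omega+\sum_{\alpha\in J}k(\alpha)\int_1^\infty s^{\kappa-1}D_sm_{\sigma_\alpha\omega}\,ds .
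\end{equation}
In particular $m_\omega\leq c\Lambda$. We have to show that the sum is small where $h$ is small.

2. Let $\rho_\alpha$ be the image of Lebesgue measure on $(0,\infty)$ under $t\mapsto-t\alpha$. Its Laplace transform on $\Ch$ is $1/\la\alpha,y\ra$. Let $\mathcal R$ denote convolution with $\sum_{\alpha\in J}k(\alpha)\la\alpha,\omega\ra\rho_\alpha$. Differentiating $1/\Delta$ in the direction $\omega$ shows that
\[
\mathcal R\Lambda=h\Lambda .
\]
In the same way, the equation $T_\omega K(u,\cdot)=\la u,\omega\ra K(u,\cdot)$ is the Laplace transform of the identity
\[
(d_u-h)\,m_u=\sum_{\alpha\in J}k(\alpha)\la\alpha,\omega\ra\,\rho_\alpha*(m_{\sigma_\alpha u}-m_u),
\]
where $d_u:=\la\omega-u,\omega\ra=\frac12|\omega-u|^2$. Put $d:=\min_{u\neq\omega}d_u$ and $A:=2|G|/d$. Choose $\eta>0$ with $\eta\leq d/2$, $A\eta\leq1/2$ and $A\kappa\eta\leq1/4$, and let $H:=\{h\leq\eta\}$. Since $m_{\sigma_\alpha u}\leq m+c\Lambda$, summation over $u\neq\omega$ yields
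\begin{equation}\label{volterra}
m\leq A\,\mathcal Rm+Ac\,h\Lambda\qquad\text{on }H.
\end{equation}
Let $\rho$ be a positive measure on $\{h\geq0\}$. Then the restriction of $\mathcal R\rho$ to $H$ depends only on the restriction of $\rho$ to $H$, and $\mathcal R\rho(H)\leq\kappa\eta\,\rho(H)$. Moreover, $\mathcal R(h\Lambda)\leq\eta\,\mathcal R\Lambda=\eta\,h\Lambda$ on $H$. Thus $(A\mathcal R)^nm(H)\to0$, and iteration of \eqref{volterra} gives $m\leq2Ac\,h\Lambda$ on $H$.

3. We have $D_s(h\Lambda)=s^{-\kappa-1}h\Lambda$, and $s^{-1}H\subseteq H$ for $s\geq1$. So on $H$ the sum in \eqref{cone} is at most
\[
2Ac\,\kappa\,h\Lambda\int_1^\infty s^{-2}ds\,\leq\,2A\kappa\eta\,c\Lambda\,\leq\,\frac c2\,\Lambda .\qedhere
\]
\end{proof}

\begin{proof}[{\bf Proof of Proposition \ref{upperprop}}]
Fix $x\in\Ch$ and consider the measures
\[
M_s:=\Delta(x+s\omega)\,\delta_{-s\omega}*\mu_{x+s\omega}\qquad(s\geq0).
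\]
Corollary \ref{factor}, with the regular point $z=x+s\omega$ and $v=(s'-s)\omega$, shows that $M_s\leq M_{s'}$ for $s\leq s'$. To identify the limit, we apply the same corollary with $z=s\omega$ and $v=x$. Here $p_s:=p(s\omega,x)\to1$. For fixed $y\in\Ch$, the Laplace transform of $M_s$ equals
\[
s^{-\kappa}\Delta(x+s\omega)\Bigl(p_s\,K^{R_\omega}(x,y)\,f_\omega(s,y)+O\bigl((1-p_s)\max_uf_u(s,y)\bigr)\Bigr).
\]
By Lemma \ref{asym}, this tends to $c'K^{R_\omega}(x,y)/\Delta(y)$ with $c'=c\,\Delta(\omega)$. By monotone convergence, the measures $M_s$ therefore increase to $c'\Lambda*\mu_x^{R_\omega}$. As $M_0=\Delta(x)\mu_x$, the assertion follows.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{box}}]
The measures $\mu_x$ and $\beta_x^b$ are $G$-equivariant and weakly continuous in $x$. So we may assume that $x\in\Ch$. Let $\alpha_1,\ldots,\alpha_l$ be the simple roots and $\omega_1,\ldots,\omega_l$ the dual basis of ${\rm span}\,R$. Then $x=x_0+\sum_{i=1}^lx_i\omega_i$ with a vector $x_0\perp R$ and numbers $x_i>0$. There are only finitely many ways to number the simple roots, so we may assume $x_1\leq\ldots\leq x_l$. Put
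\[
R_i:=R\cap{\rm span}\{\alpha_1,\ldots,\alpha_i\},\qquad J_i:=R_+\cap(R_i\setminus R_{i-1}).
\]
The sets $J_1,\ldots,J_l$ partition $R_+$. Since positive roots are non-negative combinations of the simple ones,
\begin{equation}\label{size}
\la\alpha,x\ra\asymp x_i\qquad\text{for }\alpha\in J_i.
\end{equation}

1. \emph{The lower bound.} Let $z_i:=x_0+\sum_{j>i}x_j\omega_j$. Then $z_{i-1}=z_i+x_i\omega_i$ and $R_{z_i}=R_i$. For $\alpha\in R_+\setminus R_i$ we have $\la\alpha,z_i\ra\gtrsim x_i\gtrsim\la\alpha,x_i\omega_i\ra$, and hence $p(z_i,x_i\omega_i)\gtrsim1$. Applying Corollary \ref{factor} for $i=1,\ldots,l$, we find
\[
\mu_x\,\gtrsim\,\mu^{R_1}_{x_1\omega_1}*\cdots*\mu^{R_l}_{x_l\omega_l}*\delta_{x_0}.
\]
Now use Proposition \ref{lowerprop} for the system $R_i$ and the fixed vector $\omega_i$; in this case $J=J_i$. After dilation by $x_i$, it shows that for some $\epsilon_0>0$,
\[
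\int f\,d\mu^{R_i}_{x_i\omega_i}\gtrsim\int_{[0,\epsilon_0]^{J_i}}f\Bigl(x_i\omega_i-\sum_{\alpha\in J_i}t_\alpha x_i\alpha\Bigr)\prod_{\alpha\in J_i}t_\alpha^{k(\alpha)-1}dt_\alpha\qquad(f\geq0).
\]
By \eqref{size} we may replace $t_\alpha x_i$ by $t_\alpha\la\alpha,x\ra$, at the cost of decreasing $\epsilon_0$ and changing the constant. The convolution of the resulting measures with $\delta_{x_0}$ is $\beta_x^\epsilon$.

2. \emph{The upper bound.} We use induction on the rank $l$, the case $l=0$ being trivial. Proposition \ref{upperprop} with $\omega=\omega_l$ gives, for $f\geq0$,
\[
\int f\,d\mu_x\lesssim\int\!\!\int_{(0,\infty)^{J_l}}f\Bigl(\xi-\sum_{\alpha\in J_l}t_\alpha\la\alpha,x\ra\alpha\Bigr)\prod_{\alpha\in J_l}t_\alpha^{k(\alpha)-1}dt_\alpha\;d\mu_x^{R_{l-1}}(\xi);
\]
the factor $\Delta(x)$ has been absorbed by rescaling the $t_\alpha$. We may assume that $f$ vanishes outside ${\rm co}(Gx)$. Every $\zeta\in{\rm co}(Gx)$ satisfies $\la x-\zeta,\omega_l\ra\lesssim x_l$, whereas $\la x-\xi,\omega_l\ra=0$ on the support of $\mu_x^{R_{l-1}}$. So the integrand vanishes unless $\sum_{\alpha\in J_l}t_\alpha\la\alpha,x\ra\la\alpha,\omega_l\ra\lesssim x_l$. By \eqref{size}, this confines $t$ to a cube $[0,b]^{J_l}$ which does not depend on $x$. The induction hypothesis for $\mu_x^{R_{l-1}}$ completes the proof.
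\end{proof}

\section{Proof of the main result}

In this section $g(r)$ is the path with the rates $k(\alpha)/r$, so that $\mu_x$ is the law of $X:=\int_0^1g(r)x\,dr$. For a chain $\g$ of length $n$, let $k(\g)$ be the product of the multiplicities of its $n$ reflections. Note that $\sum_{|\g|=n}k(\g)=\gamma^n$. Put $r_0:=1$. The following facts are immediate from the definition of the path.
\begin{enumerate}\itemsep=0pt
\item[(a)] The event that the first $n$ jumps follow $\g$, at times $1>r_1>\ldots>r_n$, has the density $k(\g)\,r_n^\gamma/(r_1\cdots r_n)$. Given these data, $X-\sum_{j<n}(r_j-r_{j+1})g_jx$ has the law $\mu_{r_ng_nx}$.
\item[(b)] Fix $r\in(0,1)$. The event that the jumps in $[r,1]$ are exactly those of $\g$, at times $1>r_1>\ldots>r_n>r$, has the density $k(\g)\,r^\gamma/(r_1\cdots r_n)$. Given these data, $X-\int_r^1g(r')x\,dr'$ has the law $\mu_{rg_nx}$.
\end{enumerate}
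We shall apply Theorem \ref{box} through the formula
\begin{equation}\label{scaled}
\int f\,d\beta_{ru}^{\,b}=r^{-\gamma}\int_{[0,br]^{R_+}}f\Bigl(ru+\sum_{\alpha\in R_+}t_\alpha(\sigma_\alpha u-u)\Bigr)\phi(t)\,dt .
\end{equation}
The upper bound also requires an elementary observation, which holds for every path.

\begin{lemma}\label{good}
Let $L\geq1$, $q:=|G|$, $\vartheta:=1/(2qL)$ and $\tau:=\vartheta^q/2$. Call $r\in[\tau,1]$ \emph{good} if the set $\{r'\in[r,1]:g(r')=g(r)\}$ has Lebesgue measure at least $Lr$. Then the set of good times has measure at least $\tau/q$.
\end{lemma}

\begin{proof}
For $i=0,\ldots,q$ there is an element $w_i\in G$ at which the path spends time at least $\vartheta^i/(2q)$ during $I_i:=[\vartheta^i/2,\vartheta^i]$. Two of these elements coincide, say $w_i=w_j$ with $i<j$. Let $r\in I_j$ with $g(r)=w_j$. Then $I_i\subseteq[r,1]$ and $\vartheta^i/(2q)=L\vartheta^{i+1}\geq Lr$, so $r$ is good. These $r$ form a set of measure at least $\vartheta^q/(2q)$.
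\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{main}}]
Let $\epsilon$ and $b$ be as in Theorem \ref{box}. We prove the lower bound in Steps 1 and 2, and the upper bound in Steps 3 and 4.

1. Define $\widetilde\nu_x^\g$ as in \eqref{model}, but with the factor $s_n^a$ replaced by the indicator function of $\{t_\alpha\leq\epsilon s_n\text{ for all }\alpha\}$. We claim that
\begin{equation}\label{trunc}
k(\g)\,\widetilde\nu_x^\g\lesssim\mu_x\qquad\text{for every chain }\g.
\end{equation}
Restrict $X$ to the event in (a), and insert $\mu_{r_ng_nx}\gtrsim\beta^\epsilon_{r_ng_nx}$ in the form \eqref{scaled}. The factors $r_n^{\pm\gamma}$ cancel, and $1/(r_1\cdots r_n)\geq1$. Now substitute $s_j=r_j-r_{j+1}$ for $j<n$ and put $s_n=r_n-\sum t_\alpha$. The argument of $f$ becomes the one in \eqref{model}, and the domain $\{t_\alpha\leq\epsilon r_n\}$ contains $\{t_\alpha\leq\epsilon s_n\}$. This proves \eqref{trunc}.

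2. Let $|\g|=n\leq|G|^2$. For $B\subseteq R_+$ let $S_B$ be the part of $S$ where $t_\alpha>\epsilon s_n/2$ holds exactly for $\alpha\in B$. On $S_B$ we have $t_\alpha^{k(\alpha)-1}\leq t_\alpha^{-1}\lesssim s_n^{-1}$ for $\alpha\in B$, and therefore
\begin{equation}\label{SB}
s_n^a\,\phi(t)\,\lesssim\,s_n^{\gamma+|R_+|}\prod_{\alpha\notin B}t_\alpha^{k(\alpha)-1}.
\end{equation}
Extend $\g$ to a chain $\g'$ by appending the two elements $\sigma_\alpha g_n,\,g_n$ for each $\alpha\in B$. The variables of $\widetilde\nu_x^{\g'}$ are $s_0,\ldots,s_{n-1}$; for each $\alpha\in B$, the weights $p_\alpha$ of $g_n$ and $q_\alpha$ of the subsequent element $\sigma_\alpha g_n$; the final weight $s'$; and parameters $t'_\alpha$ for $\alpha\in R_+$. The argument of $f$ is the one in \eqref{model} for $\g$, if we put
\[
s_n=s'+\sum_{\alpha\in B}p_\alpha,\qquad t_\alpha=q_\alpha+t'_\alpha\ \ (\alpha\in B),\qquad t_\alpha=t'_\alpha\ \ (\alpha\notin B).
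\]
Use $t_\alpha$ instead of $q_\alpha$ as a variable; the Jacobian is $1$. Given $(s,t)\in S_B$, all values
\[
0<p_\alpha<\frac{s_n}{2|R_+|},\qquad0<t'_\alpha<\frac{\epsilon s_n}2\qquad(\alpha\in B)
\]
are admissible, because then $q_\alpha>0$, $s'\geq s_n/2$, and $t'_\alpha\leq\epsilon s'$ for all $\alpha\in R_+$. Integration over these values leaves a density in $(s,t)$ which is a constant multiple of
\[
s_n^{|B|+\sum_{\alpha\in B}k(\alpha)}\prod_{\alpha\notin B}t_\alpha^{k(\alpha)-1}.
\]
As $s_n\leq 1$, this dominates \eqref{SB}. So the contribution of $S_B$ to $\nu_x^\g$ is $\lesssim\widetilde\nu_x^{\g'}$. Only finitely many chains $\g'$ occur, and \eqref{trunc} yields the lower bound.

3. Apply Lemma \ref{good} with $L:=\max(1,b|R_+|)$. For $f\geq0$ it gives
\[
V_kf(x)=\b E\,f(X)\leq\frac q\tau\int_\tau^1\b E\bigl[f(X)\,\mathbf 1_{\{r\text{ good}\}}\bigr]\,dr .
\]
It thus suffices to bound the integrand, uniformly in $r\in[\tau,1)$. Whether $r$ is good depends only on the path in $[r,1]$. We decompose the expectation according to the chain $\g$ in (b), and denote the resulting terms by $E_\g$.

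Let $n=|\g|$, let $n_w$ be the number of occurrences of $w\in G$ in $\g$, and put $W:=\{g_0,\ldots,g_n\}\setminus\{g_n\}$. For $w\in W$ let $\ell_w$ be the time spent at $w$ during $[r,1]$. It is the sum of $n_w$ of the variables $s_j=r_j-r_{j+1}$, $j<n$. The remaining $n_{g_n}-1$ of these variables range over a set of volume at most $1/(n_{g_n}-1)!$. Moreover, the largest of the numbers $n_w$ is at least $\lfloor n/q\rfloor+1$. Hence the image of $dr_1\cdots dr_n$ under $\ell=(\ell_w)_{w\in W}$ has a density bounded by
\[
\frac1{(n_{g_n}-1)!}\prod_{w\in W}\frac{\ell_w^{\,n_w-1}}{(n_w-1)!}\;\leq\;\frac1{\lfloor n/q\rfloor!}\prod_{w\in W}\ell_w^{\,n_w-1}.
\]
Now insert $\mu_{rg_nx}\lesssim\beta^b_{rg_nx}$ in the form \eqref{scaled}. The factors $r^{\pm\gamma}$ cancel, and $1/(r_1\cdots r_n)\leq\tau^{-n}$. The argument of $f$ becomes
\[
P(\ell,t):=\ell_*\,g_nx+\sum_{w\in W}\ell_w\,wx+\sum_{\alpha\in R_+}t_\alpha\,\sigma_\alpha g_nx,\qquad \ell_*:=1-\sum_w\ell_w-\sum_\alpha t_\alpha .
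\]
If $r$ is good, then $1-\sum\ell_w\geq(L+1)r$, while $\sum t_\alpha\leq|R_+|\,br\leq Lr$. Thus $\ell_*\geq r\geq\tau$. We conclude that, with a constant independent of $\g$,
\begin{equation}\label{Eg}
E_\g\,\lesssim\,\frac{k(\g)\,\tau^{-n}}{\lfloor n/q\rfloor!}\int_{\ell_w,\,t_\alpha\geq0,\ \ell_*\geq\tau}f(P(\ell,t))\prod_{w\in W}\ell_w^{\,n_w-1}\,\phi(t)\,d\ell\,dt .
\end{equation}

4. We finally shorten the chain. Mark the index $n$ and, for each element of $\g$, the index of its first occurrence. Between any two consecutive marked indices, erase loops until the piece is self-avoiding. There are at most $q$ pieces, so this produces a chain $\g'$ with $|\g'|\leq q^2$. It has the same elements and the same endpoint as $\g$, and its occurrence numbers satisfy $1\leq n'_w\leq n_w$. Collecting equal group elements in \eqref{model} and using Dirichlet's integral, we see that $\int f\,d\nu_x^{\g'}$ is a positive multiple of
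\[
\int_{\ell_w,\,t_\alpha,\,\ell_*\geq0}f(P(\ell,t))\;\ell_*^{\,a+n'_{g_n}-1}\prod_{w\in W}\ell_w^{\,n'_w-1}\,\phi(t)\,d\ell\,dt .
\]
Since $\ell_w\leq1$ and $\ell_*\geq\tau$ in \eqref{Eg}, and since there are only finitely many $\g'$, the integral in \eqref{Eg} is $\lesssim\int f\,d\nu_x^{\g'}$. Summation over all chains gives
\[
\sum_\g E_\g\,\lesssim\,\sum_{n=0}^\infty\frac{(\gamma/\tau)^n}{\lfloor n/q\rfloor!}\;\sum_{|\g'|\leq q^2}\int f\,d\nu_x^{\g'}.
\]
The series converges, and the proof is complete.
\end{proof}

\section{Some consequences and applications}

{\bf 1. Sharp bounds for the Dunkl kernel.}
By $G$-invariance it suffices to consider $y\in\overline\Ch$. For $x\in\b R^N$ let $x^+$ be the point of $Gx$ in $\overline\Ch$, and put
\[
e(u):=\la x^+-u,y\ra\geq0\quad(u\in Gx),\qquad
\Theta(x,y):=\max\prod_{j=0}^{n-1}\frac1{1+e(u_j)} .
\]
The maximum is taken over all sequences $x=u_0,u_1,\ldots,u_n=x^+$, $n\geq0$, in which each point is a reflection of the preceding one. Clearly sequences without repetitions suffice. We have $\Theta\leq1$ and $\Theta(x^+,y)=1$. Products over reflection sequences of a similar type appear in \cite{DH}.

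\begin{theorem}\label{kernel}
For all $x\in\b R^N$ and $y\in\overline\Ch$,
\[
K(x,y)\,\asymp\,e^{\la x^+,y\ra}\,\Theta(x,y)\prod_{\alpha\in R_+}\bigl(1+\la\alpha,x^+\ra\la\alpha,y\ra\bigr)^{-k(\alpha)} .
\]
In particular, \eqref{GSconj} holds for every finite reflection group.
\end{theorem}

\begin{proof}
Denote the product over $R_+$ by $\Psi$. For $u\in Gx$ the function
\[
F_u(r):=e^{-r\la x^+,y\ra}K(ru,y)=\int e^{-r\la x^+-\xi,y\ra}\,d\mu_u(\xi)
\]
is non-increasing in $r\geq0$. For fixed $b>0$, the integral $\int_0^be^{-tA}t^{k(\alpha)-1}dt$ is comparable to $(1+A)^{-k(\alpha)}$ for $A\geq0$. So Theorem \ref{box} gives $F_{x^+}(1)\asymp\Psi$. By \eqref{ode}, the functions $H_u(r):=r^\gamma F_u(r)$ satisfy
\begin{equation}\label{Hu}
H_u'=-e(u)H_u+\frac1r\sum_{\alpha\in R_+}k(\alpha)H_{\sigma_\alpha u}.
\end{equation}
We solve this equation on $[r/2,r]$ by variation of constants and use the monotonicity of the $F_u$. This yields, for all $\alpha\in R_+$ and $r>0$,
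\begin{equation}\label{step}
\frac{F_{\sigma_\alpha u}(r)}{1+re(u)}\,\lesssim\,F_u(r)\,\lesssim\,\frac{\max_{u'}F_{u'}(r/2)}{1+re(u)},
\end{equation}
where $u'$ runs through $u$ and its reflections. The left inequality, iterated along a maximizing sequence, shows that $F_x(1)\gtrsim\Theta\Psi$.

For the upper bound, note that each $u\in Gx$ can be joined to $x^+$ by at most $|R_+|$ simple reflections along which $e$ does not increase. Indeed, one reflects in a simple root with $\la\alpha_i,u\ra<0$ as long as there is one. By \eqref{step} it follows that
\[
F_u(r)\lesssim(1+re(u))^{|R_+|}F_{x^+}(r).
\]
Let $(u,r)$ maximize $H_u(r)$ on $Gx\times[0,1]$. Then $r>0$ and $H_u'(r)\geq0$, so \eqref{Hu} forces $re(u)\leq\gamma$. As $H_{x^+}$ is increasing, the maximum is $\lesssim H_{x^+}(r)\leq H_{x^+}(1)\asymp\Psi$. Thus $F_u(r)\lesssim r^{-\gamma}\Psi$ for all $u\in Gx$ and $0<r\leq1$.

Now iterate the right inequality in \eqref{step} $n:=|G|+|R_+|$ times. We obtain
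\[
F_x(1)\lesssim\Psi\prod_{j=0}^{n-1}\frac1{1+e(u_j)}
\]
for some sequence $x=u_0,\ldots,u_{n-1}$ in which each point is equal to the preceding one or to a reflection of it. Choose $m$ such that $e(u_m)$ is minimal. Erasing loops from $u_0,\ldots,u_m$ gives a reflection sequence from $x$ to $u_m$ which uses fewer than $|G|$ of the factors. At least $|R_+|$ factors remain, and each of them is at most $(1+e(u_m))^{-1}$. Continue from $u_m$ to $x^+$ by simple reflections as above. This requires at most $|R_+|$ factors, each at least $(1+e(u_m))^{-1}$. Hence the product is at most $\Theta(x,y)$.
\end{proof}

According to \cite{R2}, the Dunkl heat kernel $\Gamma_k(t,x,y)$ is a constant multiple of $t^{-\gamma-N/2}e^{-(|x|^2+|y|^2)/4t}K(x,y/2t)$. So we obtain:

\begin{corollary}
For all $t>0$, $x\in\b R^N$ and $y\in\overline\Ch$,
\[
\Gamma_k(t,x,y)\,\asymp\,\frac{e^{-|x^+-y|^2/4t}\;\Theta(x,y/t)}{t^{N/2}\prod_{\alpha\in R_+}\bigl(t+\la\alpha,x^+\ra\la\alpha,y\ra\bigr)^{k(\alpha)}} .
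\]
\end{corollary}

\medskip
\noindent
{\bf 2. Integrability of the density.}
The next result contains the $L^2$-theorem of \cite{L1} mentioned in the introduction.

\begin{corollary}
Let $1<p<\infty$ and $1/p+1/p'=1$, and suppose that $J:=R_+\setminus R_x$ spans $\b R^N$. Then $\mu_x$ has a density in $L^p(\b R^N)$ if and only if
\begin{equation}\label{Lp}
\sum_{\alpha\in J\setminus E}k(\alpha)>\frac{N-\dim E}{p'}\qquad\text{for every proper subspace }E\subset\b R^N.
\end{equation}
If $R$ is irreducible and $x$ is regular, this means $1/p'<\gamma/N$.
\end{corollary}

\begin{proof}
Up to constant factors, the measures $\beta_x^b$ are images of each other under dilations with centre $x$. By Theorem \ref{box} we may therefore replace $\mu_x$ by $\beta_x^1$. Up to a translation and a constant, this is the convolution of the functions $\phi_\alpha(t)=t^{k(\alpha)-1}\mathbf 1_{[0,1]}(t)$, placed on the lines $t\mapsto-t\la\alpha,x\ra\alpha$ for $\alpha\in J$.

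Let $\sigma$ denote the sum in \eqref{Lp}. The parameters with $t_\alpha\leq\delta$ for all $\alpha\in J\setminus E$ give mass $\gtrsim\delta^\sigma$ to a set of volume $O(\delta^{N-\dim E})$. By H\"older's inequality, an $L^p$-density gives mass $o(\delta^{(N-\dim E)/p'})$ to such sets as $\delta\to0$. So \eqref{Lp} is necessary.

For the converse we use a theorem of Edmonds \cite{E}: if $c\in[0,\infty)^J$ satisfies $\sum_{\alpha\in J\setminus E}c_\alpha\geq N-\dim E$ for all subspaces $E$, then $c$ dominates a convex combination $\theta$ of indicator vectors of bases $B\subseteq J$ of $\b R^N$. By \eqref{Lp} this applies to $c=(1-\delta)p'k$ with small $\delta>0$, so that $\theta_\alpha/p'<k(\alpha)$. For each basis $B$, convolution along the lines is bounded from $\prod_{\alpha\in B}L^p(\b R)\times\prod_{\alpha\notin B}L^1(\b R)$ to $L^p(\b R^N)$. By multilinear Riesz--Thorin interpolation it is also bounded on $\prod_\alpha L^{p_\alpha}(\b R)$, where $1-1/p_\alpha=\theta_\alpha/p'$. Finally $\phi_\alpha\in L^{p_\alpha}$, because $1-1/p_\alpha<k(\alpha)$.

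If $R$ is irreducible, then $\sum_{\alpha\in R_+}k(\alpha)\la\alpha,\xi\ra^2=2\gamma|\xi|^2/N$. Summation over an orthonormal basis of $E^\perp$ gives $\sum_{\alpha\in R_+\setminus E}k(\alpha)\geq\gamma(N-\dim E)/N$, with equality for $E=\{0\}$. This proves the last assertion.
\end{proof}

\medskip
\noindent
{\bf 3. The range of positivity.}
We close by showing that the hypothesis $k\geq0$ of \cite{R1} cannot be weakened. The argument is independent of the preceding sections.

\begin{proposition}\label{converse}
Let $k:R\to\b C$ be regular. If $V_k$ maps non-negative polynomials to non-negative polynomials, then $k\geq0$.
\end{proposition}

\begin{proof}
Let $R'$ be an irreducible component of $R$. Choose $x,y\in{\rm span}\,R'$ such that $x$ is regular for $R'$ and the numbers $\la u,y\ra$, $u\in Gx$, are distinct. By the intertwining relation, the series $F_u(r):=\sum_nr^n\,V_k(\la\cdot,y\ra^n)(u)/n!$ solve
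\begin{equation}\label{sys}
F_u'=\la u,y\ra F_u+\frac1r\sum_{\alpha\in R'\cap R_+}k(\alpha)(F_{\sigma_\alpha u}-F_u)\qquad(u\in Gx).
\end{equation}
They converge for all $r$, as the only finite singularity is a simple pole at $r=0$. The Taylor polynomials of even degree of the exponential function are positive and convex, $V_k$ commutes with $G$, and $\sum_ggy=0$. So the positivity of $V_k$ implies that $F_u(r)\geq0$ and $\sum_uF_u(r)\geq1$ for real $r$.

The leading matrix of \eqref{sys} at infinity is diagonal with distinct real entries. By the asymptotic theory of irregular singular points (\cite{CL}, Ch.~5), there is a fundamental system of solutions, indexed by $v\in Gx$, of the form
\[
e^{r\la v,y\ra}\,r^{-\gamma'}\bigl(\mathbf e_v+a^{(v)}/r+O(r^{-2})\bigr)\qquad(r\to+\infty).
\]
Here $\mathbf e_v$ is the unit vector with index $v$, and $\gamma'=\sum_{\alpha\in R'\cap R_+}k(\alpha)$. Substitution into \eqref{sys} gives $a^{(v)}_{\sigma_\alpha v}=k(\alpha)/\la v-\sigma_\alpha v,y\ra$. Among the indices which occur in the expansion of $F$, let $v$ have the largest value $\la v,y\ra$. Then $\la v,y\ra\geq0$, because $F$ does not tend to $0$. Moreover,
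\[
\frac{k(\alpha)}{\la\alpha,v\ra\la\alpha,y\ra}=\lim_{r\to\infty}\frac{rF_{\sigma_\alpha v}(r)}{F_v(r)}\geq0\qquad(\alpha\in R').
\]
In particular, $k$ is real on $R'$. Suppose that $k<0$ on an orbit $O\subseteq R'$. Then $\sum_{\alpha\in O}\la\alpha,v\ra\la\alpha,y\ra<0$. By irreducibility, this sum is a positive multiple of $\la v,y\ra$, which is a contradiction.
\end{proof}

\end{document}
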